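\documentclass[a4paper,leqno]{amsart}

\usepackage{amssymb,amsthm,amsmath}

\newcommand{\bn}{\mathbb N}
\newcommand{\bz}{\mathbb Z}
\newcommand{\br}{\mathbb R}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\symdif}{\bigtriangleup}
\newcommand{\vare}{\varepsilon}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qn}{Question}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\begin{document}

\title[Hilbert space in superreflexive spaces]{Hilbert space embeds coarsely
into every infinite-dimensional superreflexive space}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
It is shown that every infinite-dimensional superreflexive Banach space contains a bi-Lipschitz copy of a snowflake of $\ell_2$. In particular, $\ell_2$ embeds coarsely and uniformly into every such space, which solves a problem of Baudier, Lancien and Schlumprecht. If the modulus of convexity of the target has power type $q$, then all snowflake exponents $\theta<2/q$ are obtained, and the threshold $2/q$ is best possible.
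\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and Background}

By Dvoretzky's theorem, all finite subsets of $\ell_2$ can be found, almost isometrically, in any infinite-dimensional Banach space. One would like to know which spaces contain the whole of $\ell_2$ in some nonlinear sense. For coarse embeddings the question gained interest from the theorems of Yu~\cite{Yu} and of Kasparov and Yu~\cite{KY}. They derive the coarse Novikov conjecture for a space of bounded geometry from a coarse embedding into a Hilbert space and into a superreflexive space, respectively.

In 2006 Nowak~\cite{Nowak} embedded $\ell_2$ coarsely into $\ell_p$ for all $1\leq p<\infty$. Ostrovskii~\cite[Theorem 5.1]{Ostrovskii} extended this to every space that has an infinite-dimensional subspace with an unconditional basis and nontrivial cotype. He also showed that locally finite subsets of $\ell_2$ admit bi-Lipschitz embeddings into all infinite-dimensional Banach spaces, and proper subsets were later treated by Baudier and Lancien~\cite{BaudierLancien}. Whether $\ell_2$ itself always embeds coarsely~\cite[Problem 14]{GLZ} was decided by Baudier, Lancien and Schlumprecht~\cite{BLS}: it does not embed into Tsirelson's original space $T^*$. This space is reflexive but not superreflexive, and they posed the following problem~\cite[Problem 5.1]{BLS}.
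\begin{quote}
\emph{Does $\ell_2$ coarsely embed into every infinite-dimensional superreflexive Banach space?}
\end{quote}
We prove that it does.

To our knowledge, Ostrovskii's theorem was the best general result in this direction. It does not cover all superreflexive spaces, since Ferenczi~\cite{Ferenczi} constructed one with no unconditional basic sequence. Unconditionality enters Ostrovskii's proof twice. First, a single scale is handled by the generalized Mazur maps of Odell and Schlumprecht~\cite{OS}. Such maps also come from complex interpolation~\cite{Daher}, but in both cases the space needs additional structure. Second, different scales are placed in different summands of an unconditional decomposition. The general gluing theorems of Rosendal~\cite{Rosendal} likewise replace the target $X$ by $X\oplus X$ or $\ell_p(X)$. Our construction uses neither a Mazur map nor a decomposition of the target.

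\subsection{Notation and Definitions}

All normed spaces are real, $S_X$ is the unit sphere of $X$, and we write $\ip{v^*}{v}$ for the value of $v^*\in X^*$ at $v\in X$.

Suppose that a map $f$ from a metric space $(M,d)$ into $X$ satisfies
\[
\rho\big(d(x,y)\big)\leq\norm{f(x)-f(y)}\leq\omega\big(d(x,y)\big)\qquad(x,y\in M)
\]
for some nondecreasing $\rho,\omega\colon[0,\infty)\to[0,\infty)$. It is a \emph{coarse embedding} if one can have $\rho(t)\to\infty$ as $t\to\infty$. It is a \emph{uniform embedding} if one can have $\omega(t)\to0$ as $t\to0$ and $\rho(t)>0$ for $t>0$. It is a \emph{bi-Lipschitz embedding with distortion at most $D$} if one can take $\rho(t)=at$ and $\omega(t)=Dat$ with $a>0$. We write $c_X(M)$ for the infimum of those $D$ for which such a map exists.

For $0<\theta\leq1$, the \emph{$\theta$-snowflake} of $M$ is $M^{(\theta)}=(M,d^\theta)$. A bi-Lipschitz embedding of $M^{(\theta)}$ is both a coarse and a uniform embedding of $M$. We shall estimate the \emph{snowflake exponent}
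\[
s(X)=\sup\big\{\theta\in(0,1]:\,c_X(\ell_2^{(\theta)})<\infty\big\}\qquad(\sup\emptyset=0)\ .
\]

The modulus of convexity of $X$ is
\[
\delta_X(\vare)=\inf\big\{1-\tfrac12\norm{u+v}:\,u,v\in S_X,\ \norm{u-v}\geq\vare\big\}\qquad(0\leq\vare\leq2)\ ,
\]
and $X$ is \emph{uniformly convex} if $\delta_X(\vare)>0$ for all $\vare>0$. For $2\leq q<\infty$ we call $X$ \emph{$q$-uniformly convex with constant $K$} if $\delta_X(\vare)\geq(\vare/K)^q$ for all $\vare$. Taking $\vare=2$ shows that $K\geq2$. By Pisier's refinement~\cite{Pisier} of Enflo's theorem~\cite{Enflo}, a Banach space is superreflexive if and only if it has an equivalent norm that is $q$-uniformly convex for some $2\leq q<\infty$.

A symmetric function $\kappa\colon\Omega\times\Omega\to\br$ is a \emph{strictly positive definite kernel} if the matrix $\big(\kappa(x_i,x_j)\big)_{i,j}$ is positive definite for all distinct $x_1,\dots,x_m\in\Omega$. The example we need is the Gaussian kernel $\exp(-\norm{x-y}_2^2/R^2)$ on $\ell_2$, where $R>0$ (see~\cite{Schoenberg}). Indeed, if $g$ is a standard Gaussian vector in the span of $x_1,\dots,x_m$, then
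\[
\sum_{j,k}a_ja_k\exp\big(-\norm{x_j-x_k}_2^2/R^2\big)
=\mathbb E\,\Big\lvert\sum_j a_j\exp\big(i\sqrt2\,\ip{g}{x_j}/R\big)\Big\rvert^2
\]
for real $a_1,\dots,a_m$, and distinct characters are linearly independent.

\subsection{Stratifications and norming functionals}

The proof has some resemblance to the work of Baudier, Freeman, Schlumprecht and Zs\'ak~\cite{BFSZ} on the infinite Hamming cube $\Delta_\infty$, the set of finite subsets of $\bn$ with the metric $\abs{\sigma\symdif\tau}$. In their terminology, an increasing sequence of subsets that exhausts a space is a \emph{stratification}, its terms are \emph{segments}, and the differences of consecutive terms are \emph{layers}. Their embedding of $\Delta_\infty$ into $C([0,\omega^\omega])$ has three features.
\begin{enumerate}
\item The segments are embedded exactly, and each further layer is paid for by one more Cantor--Bendixson derivative of the underlying compact space.
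\item Each lower estimate is certified by a functional that is built together with the map.
\item The maps are added up with rapidly growing parameters, and a lower estimate for the sum is read off from a single summand.
\end{enumerate}
Our proof has analogues of all three, paying for a layer with one more dimension.

Two things are different when the target is an arbitrary space. There are no explicit functionals, so they have to be found at the same time as the points. Also, the metric cannot be the quantity that is preserved exactly, because a reflexive space containing a bi-Lipschitz copy of $\ell_2$ contains a linear copy~\cite[Chapter 7]{BL}. We preserve a Gram matrix instead. For a normed space $X$ put
\[
\Gamma_X=\big\{(v,v^*)\in X\times X^*:\,\ip{v^*}{v}=\norm{v}^2=\norm{v^*}^2\big\}\ ,
\]
and equip $X\times X^*$ with the symmetric bilinear form
\[
\big[(v,v^*),(w,w^*)\big]=\tfrac12\big(\ip{v^*}{w}+\ip{w^*}{v}\big)\ .
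\]
This form is indefinite. However, for $z=(v,v^*)$ and $z'=(w,w^*)$ in $\Gamma_X$ we have $[z,z]=\norm v^2$ and
\begin{equation}\label{eq:monotone}
[z-z',z-z']=\ip{v^*-w^*}{v-w}\geq\big(\norm v-\norm w\big)^2\geq0\ .
\end{equation}
Thus $\Gamma_X$ is a monotone set in the sense of Minty~\cite{Minty62}, whose theory is a classical source of extension theorems for systems of inequalities~\cite{Minty70}. Our main observation is that one spare dimension gives an extension theorem for \emph{equalities}, and these yield upper and lower estimates at once.

\subsection{Organization of the paper}

In Section~\ref{segments} we show that every strictly positive definite kernel on a countable set, equal to $1$ on the diagonal, is a Gram matrix of elements of $\Gamma_X$. Here $X$ is any infinite-dimensional normed space. In Section~\ref{embeddings} we deduce that
\[
c_X(\ell_2^{(\theta)})\leq\frac{145K}{2-q\theta}\qquad(0<\theta<2/q)
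\]
for every infinite-dimensional Banach space $X$ that is $q$-uniformly convex with constant $K$. In Section~\ref{sharp} we recall how the segments of the Hamming cube prevent any improvement of the threshold $2/q$. Section~\ref{applications} contains the solution of the problem of Baudier, Lancien and Schlumprecht, further consequences, and some questions.

\section{Exact embeddings of the segments}\label{segments}

\subsection{Minty's parametrization}

The first proposition is a finite-dimensional form of Minty's theorem~\cite{Minty62}. We give a proof, whose first half uses Moreau's proximal map~\cite{Moreau}. Orthogonality in $E\times E^*$ always refers to the form $[\cdot,\cdot]$.

\begin{prop}[Minty]\label{minty}
Let $E$ be a normed space of finite dimension $d\geq1$. Then $[\cdot,\cdot]$ has signature $(d,d)$. Let $E\times E^*=P\oplus N$ be an orthogonal decomposition such that the form is positive definite on $P$ and negative definite on $N$, and let $\pi$ be the projection onto $P$ along $N$. Then $\pi$ maps $\Gamma_E$ homeomorphically onto $P$.
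\end{prop}

\begin{proof}
Fix an auxiliary inner product on $E$, with norm $\abs{\cdot}$, and use it to identify $E^*$ with $E$ as a vector space. For $z=(v,v^*)$ we have
\[
[z,z]=\tfrac14\big(\abs{v+v^*}^2-\abs{v-v^*}^2\big)\ .
\]
Hence the signature is $(d,d)$, and $\dim P=d$.

We first show that $S\colon\Gamma_E\to E$, $S(v,v^*)=v+v^*$, is a homeomorphism. By~\eqref{eq:monotone},
\[
\abs{S(v,v^*)-S(w,w^*)}^2\geq\abs{v-w}^2+\abs{v^*-w^*}^2\ ,
\]
so only surjectivity needs proof. Given $u\in E$, let $v$ minimize the function $w\mapsto\frac12\norm w^2+\frac12\abs{w-u}^2$, and put $v^*=u-v$. Compare the values at $v$ and at $v+t(w-v)$, use the convexity of $\norm{\cdot}^2$, and let $t\downarrow0$. This gives
\[
\tfrac12\norm w^2-\tfrac12\norm v^2\geq\ip{v^*}{w-v}\qquad(w\in E)\ .
\]
With $\norm{v^*}$ denoting the dual norm, it follows that
\[
\tfrac12\norm{v^*}^2=\sup_{w\in E}\big(\ip{v^*}{w}-\tfrac12\norm w^2\big)\leq\ip{v^*}{v}-\tfrac12\norm v^2\ .
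\]
Since $\ip{v^*}{v}\leq\norm{v^*}\norm v$, this forces $\ip{v^*}{v}=\norm v^2=\norm{v^*}^2$. So $(v,v^*)\in\Gamma_E$ and $S(v,v^*)=u$.

Next, the formula
\[
\norm{z}_0^2=[\pi z,\pi z]-[z-\pi z,z-\pi z]=2[\pi z,\pi z]-[z,z]
\]
defines a Euclidean norm on $E\times E^*$. By~\eqref{eq:monotone},
\[
\norm{z-z'}_0^2\leq2\norm{\pi z-\pi z'}_0^2\qquad(z,z'\in\Gamma_E)\ .
\]
Thus $\pi$ is bi-Lipschitz on the closed set $\Gamma_E$, and $\pi(\Gamma_E)$ is closed in $P$. On the other hand, $\pi\circ S^{-1}\colon E\to P$ is a continuous injection between spaces of dimension $d$. Its range $\pi(\Gamma_E)$ is therefore open, by Brouwer's theorem on invariance of domain. Hence $\pi(\Gamma_E)=P$.
\end{proof}

\subsection{Adding a layer}

In the next proposition the given points are not required to lie in $\Gamma_E$, and no lower bound on the eigenvalues of the matrix is needed.

\begin{prop}\label{layer}
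Let $m\geq0$, let $(g_{ij})_{i,j=1}^{m+1}$ be a symmetric positive definite matrix, and let $E$ be a normed space of finite dimension $d>m$. Suppose that $z_1,\dots,z_m\in E\times E^*$ satisfy $[z_i,z_j]=g_{ij}$ for $1\leq i,j\leq m$. Then there is $z\in\Gamma_E$ with
\[
[z,z_i]=g_{i,m+1}\quad(1\leq i\leq m)\qquad\text{and}\qquad[z,z]=g_{m+1,m+1}\ .
\]
\end{prop}

\begin{proof}
The vectors $z_1,\dots,z_m$ are linearly independent, and the form is positive definite on their span $P_0$. Hence $E\times E^*=P_0\oplus P_0^\perp$, and the form has signature $(d-m,d)$ on $P_0^\perp$. Choose an orthogonal decomposition $P_0^\perp=P_1\oplus N$ with the form positive definite on $P_1$ and negative definite on $N$. Since $d>m$, there is a nonzero $h\in P_1$. Put $P=P_0\oplus P_1$, and let $\pi$ be the projection onto $P$ along $N$.

Let $p=\sum_{i=1}^ma_iz_i$ be the element of $P_0$ with $[p,z_i]=g_{i,m+1}$ for $1\leq i\leq m$ (so $p=0$ if $m=0$). Evaluating the quadratic form of $(g_{ij})$ at $(a_1,\dots,a_m,-1)$ gives
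\begin{equation}\label{eq:schur}
g_{m+1,m+1}-[p,p]>0\ .
\end{equation}
By Proposition~\ref{minty} there is a continuous curve $t\mapsto z(t)$ in $\Gamma_E$ such that
\[
\pi z(t)=p+th\qquad(t\geq0)\ .
\]
Since $z(t)-p\in P_1\oplus N=P_0^\perp$, we have
\[
[z(t),z_i]=g_{i,m+1}\qquad(1\leq i\leq m,\ t\geq0)\ .
\]
It remains to choose $t$. As $z(0)-p\in N$, inequality~\eqref{eq:schur} yields
\[
[z(0),z(0)]=[p,p]+[z(0)-p,z(0)-p]\leq[p,p]<g_{m+1,m+1}\ .
\]
The curve is unbounded because its image under $\pi$ is unbounded. Both coordinates of $z(t)\in\Gamma_E$ have norm $[z(t),z(t)]^{1/2}$, so the continuous function $t\mapsto[z(t),z(t)]$ is unbounded above. It therefore takes the value $g_{m+1,m+1}$.
\end{proof}

Nothing is lost in this step, so it can be repeated indefinitely. We do so for countably many kernels simultaneously. Property~\eqref{eq:triangular} below will take the place of an unconditional decomposition of the target.

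\begin{thm}\label{gram}
Let $X$ be an infinite-dimensional normed space and let $\Omega$ be a nonempty countable set. For $n\in\bz$, let $\kappa_n$ be a strictly positive definite kernel on $\Omega$ with $\kappa_n(x,x)=1$ for all $x$. Then there are maps $f_n\colon\Omega\to S_X$ and $f_n^*\colon\Omega\to S_{X^*}$ such that, for all $x,y\in\Omega$,
\begin{align}
\ip{f_n^*(x)}{f_n(y)}+\ip{f_n^*(y)}{f_n(x)}&=2\kappa_n(x,y)&&(n\in\bz)\ ,\label{eq:gram}\\
\ip{f_n^*(x)}{f_{n'}(y)}&=0&&(n<n')\ .\label{eq:triangular}
\end{align}
\end{thm}

\begin{proof}
Fix a stratification $\emptyset=A_0\subset A_1\subset\dots$ of $\bz\times\Omega$ in which each $A_{k+1}\setminus A_k$ is a single point. Assume that unit vectors $f_r(y)$ and unit functionals $f_r^*(y)$ have been chosen for $(r,y)\in A_k$, and that all instances of~\eqref{eq:gram} and~\eqref{eq:triangular} involving only these are true. Let $A_{k+1}\setminus A_k=\{(n,x)\}$. Let $x_1,\dots,x_m$ list the points $y$ with $(n,y)\in A_k$, and put $x_{m+1}=x$. Define
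\begin{align*}
V&=\operatorname{span}\big\{f_r(y):\,(r,y)\in A_k,\ r>n\big\}\ ,\\
Y&=\big\{v\in X:\,\ip{f_r^*(y)}{v}=0\text{ whenever }(r,y)\in A_k\text{ and }r<n\big\}\ .
\end{align*}
The known instances of~\eqref{eq:triangular} show that $V\subset Y$, and that for $1\leq i\leq m$ the vector $f_n(x_i)$ lies in $Y$ and the functional $f_n^*(x_i)$ vanishes on $V$.

Since $Y$ has finite codimension in $X$, there is a finite-dimensional subspace $W\subset Y$ which contains $V$ and $f_n(x_1),\dots,f_n(x_m)$ and satisfies $\dim W/V>m$. Give $E=W/V$ the quotient norm, and let $Q\colon W\to E$ be the quotient map. For $1\leq i\leq m$ put $u_i=Qf_n(x_i)$, and let $u_i^*\in E^*$ be the functional for which $u_i^*\circ Q$ is the restriction of $f_n^*(x_i)$ to $W$. The pairs $z_i=(u_i,u_i^*)$ satisfy $[z_i,z_j]=\kappa_n(x_i,x_j)$.

We apply Proposition~\ref{layer} to the matrix $\big(\kappa_n(x_i,x_j)\big)_{i,j=1}^{m+1}$. It provides $u\in S_E$ and $u^*\in S_{E^*}$ with $\ip{u^*}{u}=1$ and
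\[
\ip{u^*}{u_i}+\ip{u_i^*}{u}=2\kappa_n(x,x_i)\qquad(1\leq i\leq m)\ .
\]
As $W$ is finite-dimensional, there is $f_n(x)\in S_W$ with $Qf_n(x)=u$. The functional $u^*\circ Q$ has norm one on $W$, and we let $f_n^*(x)\in S_{X^*}$ be a Hahn--Banach extension of it. Then~\eqref{eq:gram} holds for the pairs $(x,x)$ and $(x,x_i)$. The new instances of~\eqref{eq:triangular} say that $f_n(x)\in Y$ and that $f_n^*(x)$ vanishes on $V$, and both are true by construction. This completes the induction.
\end{proof}

\section{Embeddings of Hilbert space}\label{embeddings}

\subsection{Embedding a single scale}

Let $f_n$ and $f_n^*$ be as in Theorem~\ref{gram}. Taking $y=x$ in~\eqref{eq:gram} gives $\ip{f_n^*(x)}{f_n(x)}=1$. Hence, with the same sign throughout,
\begin{equation}\label{eq:pm}
\ip{f_n^*(x)\pm f_n^*(y)}{f_n(x)\pm f_n(y)}=2\pm2\kappa_n(x,y)\ .
\end{equation}
The functional on the left has norm at most $2$, and so
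\begin{equation}\label{eq:two-sided}
\norm{f_n(x)\pm f_n(y)}\geq1\pm\kappa_n(x,y)\ .
\end{equation}
With the minus sign this separates points. With the plus sign it gives
\begin{equation}\label{eq:modulus}
\delta_X\big(\norm{f_n(x)-f_n(y)}\big)\leq\tfrac12\big(1-\kappa_n(x,y)\big)\ .
\end{equation}
Uniform convexity will be used only through~\eqref{eq:modulus}.

\begin{thm}\label{sphere}
Let $X$ be an infinite-dimensional uniformly convex Banach space. Then $\ell_2$ embeds uniformly into $S_X$.
\end{thm}

\begin{proof}
Apply Theorem~\ref{gram} to a countable dense set $\Omega\subset\ell_2$, with every $\kappa_n(x,y)$ equal to $\exp(-\norm{x-y}_2^2)$. By~\eqref{eq:modulus} we have $\norm{f_0(x)-f_0(y)}<\vare$ whenever $\norm{x-y}_2^2<2\delta_X(\vare)$. So $f_0$ extends to a uniformly continuous map $f\colon\ell_2\to S_X$. By~\eqref{eq:two-sided} and continuity,
\[
\norm{f(x)-f(y)}\geq1-\exp(-\norm{x-y}_2^2)\qquad(x,y\in\ell_2)\ .\qedhere
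\]
\end{proof}

\subsection{$\boldsymbol{X}$-distortion of the snowflakes of $\boldsymbol{\ell_2}$}

We now add up the scales with geometric weights, as in Assouad's embedding theorem~\cite{Assouad}. The functional attached to a given scale annihilates all larger scales by~\eqref{eq:triangular}, and the weights take care of the smaller ones.

\begin{thm}\label{snowflake}
Let $2\leq q<\infty$, and let $X$ be an infinite-dimensional Banach space which is $q$-uniformly convex with constant $K$. For every $0<\theta<2/q$ there is a map $F\colon\ell_2\to X$ such that
\begin{equation}\label{eq:main}
\frac1{34}\norm{x-y}_2^\theta\leq\norm{F(x)-F(y)}\leq\frac{17K}{4(2-q\theta)}\norm{x-y}_2^\theta
\end{equation}
for all $x,y\in\ell_2$. In particular, $c_X(\ell_2^{(\theta)})\leq145K/(2-q\theta)$ and $s(X)\geq2/q$.
\end{thm}

\begin{proof}
Put
\[
L=17^{1/\theta}\ ,\qquad\alpha=\frac2q-\theta\ ,\qquad\gamma=1-\frac{q\theta}2\ .
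\]
Then $0<\gamma<1$ and $\alpha/\theta=2\gamma/(q\theta)\geq\gamma$. Since $a\mapsto1-17^{-a}$ is concave,
\begin{equation}\label{eq:ratio}
1-L^{-\alpha}\geq1-17^{-\gamma}\geq\tfrac{16}{17}\gamma\ .
\end{equation}
Let $\Omega$ be a countable dense subset of $\ell_2$ containing $0$. Let $f_n$ and $f_n^*$ be given by Theorem~\ref{gram} for the kernels
\[
\kappa_n(x,y)=\exp\big(-\norm{x-y}_2^2/L^{2n}\big)\qquad(n\in\bz)\ .
\]
We define
\[
F(x)=\sum_{n\in\bz}17^n\big(f_n(x)-f_n(0)\big)\qquad(x\in\Omega)\ .
\]
Absolute convergence of this series is the case $y=0$ of~\eqref{eq:upper} below.

Fix distinct $x,y\in\Omega$. Write $t=\norm{x-y}_2$ and $w_n=f_n(x)-f_n(y)$, and let $r$ be the integer with $L^r\leq t<L^{r+1}$. Thus $17^r\leq t^\theta<17^{r+1}$.

We begin with the upper estimate. Since $\norm{w_n}\leq2\leq K$ and $\gamma<1$,
\[
\sum_{n\leq r}17^n\norm{w_n}\leq\frac{17K}{16}\,17^r\leq\frac{17K}{16\gamma}\,t^\theta\ .
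\]
From~\eqref{eq:modulus} and the inequality $1-e^{-a}\leq a$ we get $\norm{w_n}\leq K(t/L^n)^{2/q}$. Using $17^n=L^{n\theta}$, then $t<L^{r+1}$, and then~\eqref{eq:ratio}, we obtain
\[
\sum_{n>r}17^n\norm{w_n}\leq Kt^\theta\sum_{n>r}\Big(\frac t{L^n}\Big)^{\alpha}
\leq\frac{Kt^\theta}{1-L^{-\alpha}}\leq\frac{17K}{16\gamma}\,t^\theta\ .
\]
Adding the two bounds gives
\begin{equation}\label{eq:upper}
\sum_{n\in\bz}17^n\norm{w_n}\leq\frac{17K}{8\gamma}\,t^\theta=\frac{17K}{4(2-q\theta)}\,t^\theta\ .
\end{equation}
As $F(x)-F(y)=\sum_n17^nw_n$, the right-hand inequality in~\eqref{eq:main} follows.

For the lower estimate we use the functional $w^*=f_r^*(x)-f_r^*(y)$, which has norm at most $2$. If $n>r$, then $\ip{w^*}{w_n}=0$ by~\eqref{eq:triangular}. If $n<r$, then $\abs{\ip{w^*}{w_n}}\leq4$. Finally, since $t\geq L^r$, identity~\eqref{eq:pm} gives
\[
\ip{w^*}{w_r}=2-2\kappa_r(x,y)\geq2-\frac2e>\frac54\ .
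\]
Consequently,
\[
2\norm{F(x)-F(y)}\geq\sum_{n\leq r}17^n\ip{w^*}{w_n}
\geq\frac54\,17^r-4\sum_{n<r}17^n=17^r>\frac{t^\theta}{17}\ .
\]
We have proved~\eqref{eq:main} on $\Omega$. In particular $F$ is uniformly continuous, and its continuous extension to $\ell_2$ satisfies~\eqref{eq:main} everywhere.
\end{proof}

\section{Estimating the snowflake exponent from above}\label{sharp}

The obstruction in this section is known (see~\cite{KR,Baudier}). We include it to show that it meets the bound of Theorem~\ref{snowflake}.

For an infinite set $\mathbb M\subset\bn$, let $[\mathbb M]^k$ be the family of its $k$-element subsets. For $\sigma,\tau\in[\bn]^k$, let $d_H(\sigma,\tau)$ be the number of positions in which the increasing enumerations of $\sigma$ and $\tau$ differ. Note that $\abs{\sigma\symdif\tau}\leq2d_H(\sigma,\tau)$. We use the following result of~\cite{KR}, in the form recalled in~\cite[Section 1.1]{BLS}.

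\begin{thm}[Kalton--Randrianarivony]\label{kr}
Let $1<q<\infty$ and $k\in\bn$, and let $g\colon([\bn]^k,d_H)\to\ell_q$ be $\lambda$-Lipschitz. Then there is an infinite set $\mathbb M\subset\bn$ such that $\norm{g(\sigma)-g(\tau)}\leq3\lambda k^{1/q}$ for all $\sigma,\tau\in[\mathbb M]^k$.
\end{thm}

\begin{cor}\label{exponent}
Let $2\leq q<\infty$. The least value of $s(X)$ among infinite-dimensional $q$-uniformly convex Banach spaces $X$ is $2/q$.
\end{cor}

\begin{proof}
By Clarkson's inequality, $\ell_q$ is $q$-uniformly convex. In view of Theorem~\ref{snowflake}, it is enough to check that $s(\ell_q)\leq2/q$. Suppose that $0<\theta\leq1$ and that $F\colon\ell_2\to\ell_q$ satisfies
\[
\norm{x-y}_2^\theta\leq\norm{F(x)-F(y)}\leq D\norm{x-y}_2^\theta\qquad(x,y\in\ell_2)\ .
\]
For $\sigma\in[\bn]^k$ let $g(\sigma)=F(\mathbf 1_\sigma)$. Since $\norm{\mathbf 1_\sigma-\mathbf 1_\tau}_2^2=\abs{\sigma\symdif\tau}$, the map $g$ is $2^{\theta/2}D$-Lipschitz for $d_H$. Take $\mathbb M$ from Theorem~\ref{kr} and two disjoint sets $\sigma,\tau\in[\mathbb M]^k$. Then
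\[
(2k)^{\theta/2}\leq\norm{g(\sigma)-g(\tau)}\leq3\cdot2^{\theta/2}Dk^{1/q}\ .
\]
As $k$ is arbitrary, $\theta\leq2/q$.
\end{proof}

\begin{rem}
For $q=2$ the endpoint $\theta=2/q$ must be excluded from Theorem~\ref{snowflake}. Indeed, for $1<p<2$ the space $\ell_p$ is $2$-uniformly convex. It is reflexive and contains no linear copy of $\ell_2$, hence no bi-Lipschitz copy~\cite[Chapter 7]{BL}.
\end{rem}

\section{Applications and open problems}\label{applications}

We can now answer Problem 5.1 of~\cite{BLS}.

\begin{cor}\label{superreflexive}
Let $X$ be a Banach space with an infinite-dimensional superreflexive subspace. Then $\ell_2^{(\theta)}$ admits a bi-Lipschitz embedding into $X$ for all sufficiently small $\theta>0$. In particular, there is a map $\ell_2\to X$ which is both a coarse and a uniform embedding.
\end{cor}

\begin{proof}
By Pisier's theorem the subspace has an equivalent $q$-uniformly convex norm for some $2\leq q<\infty$. Apply Theorem~\ref{snowflake} with $\theta<2/q$. Returning to the original norm changes only the constants in~\eqref{eq:main}.
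\end{proof}

No infinite-dimensional Banach space embeds coarsely into all infinite-dimensional Banach spaces~\cite[Corollary C]{BLS}. Within the superreflexive class, $\ell_2$ is such a least element. This identifies the metric spaces that are common to the whole class.

\begin{cor}
A metric space embeds coarsely (respectively, uniformly) into every infinite-dimensional superreflexive Banach space if and only if it embeds coarsely (respectively, uniformly) into $\ell_2$.
\end{cor}

\begin{proof}
One implication holds because $\ell_2$ is superreflexive. For the other, compose with the map of Corollary~\ref{superreflexive}.
\end{proof}

Coarse embeddings of the Hamming cube into superreflexive spaces can be obtained from spreading models~\cite[Section 3]{BLS}. The cube is a discrete subset of $L_1$, and we are now able to embed all of $L_1$.

\begin{cor}
Let $1\leq p\leq2\leq q<\infty$, and let $X$ be an infinite-dimensional $q$-uniformly convex Banach space. If $0<\theta<p/q$, then the $\theta$-snowflake of $L_p[0,1]$ admits a bi-Lipschitz embedding into $X$.
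\end{cor}

\begin{proof}
By Schoenberg's theorem~\cite{Schoenberg}, the $\frac p2$-snowflake of $L_p[0,1]$ embeds isometrically into $\ell_2$. Compose this embedding with the map of Theorem~\ref{snowflake} for the exponent $2\theta/p<2/q$.
\end{proof}

We end with two questions that our method does not answer. Theorem~\ref{gram} holds in every infinite-dimensional space, including $T^*$, so some geometric hypothesis is needed to extract an upper estimate from it. Nontrivial cotype is a natural candidate.

\begin{qn}
Does $\ell_2$ coarsely embed into every infinite-dimensional Banach space with nontrivial cotype?
\end{qn}

By Ostrovskii's theorem and Corollary~\ref{superreflexive}, a counterexample could contain neither an unconditional basic sequence nor an infinite-dimensional superreflexive subspace. We also leave open Problem 5.2 of~\cite{BLS}, which asks whether a spreading model not equivalent to $\mathrm c_0$ is enough.

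The second question concerns the endpoint. For $q>2$, Albiac and Baudier~\cite{AB} showed that $\ell_2^{(2/q)}$ admits a bi-Lipschitz embedding into $\ell_q$.

\begin{qn}
Let $2<q<\infty$. Does $\ell_2^{(2/q)}$ admit a bi-Lipschitz embedding into every infinite-dimensional $q$-uniformly convex Banach space?
\end{qn}

\end{document}
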